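# Exact Differentials and Immersions of Affine Varieties

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

This paper is about the immersion problem for affine varieties. Let $k$ be a field of characteristic zero, $A$ a finitely generated $k$-algebra of dimension $d$, and $X=\operatorname{Spec}A$. A morphism $(f_1,\dots,f_m):X\to\mathbb A^m$ is called an *immersion* if $df_1,\dots,df_m$ generate $\Omega_A=\Omega_{A/k}$. The word is used as in differential topology. It means "unramified", and neither injectivity nor properness is required.

If $X$ immerses in $\mathbb A^m$, then $\Omega_A$ is generated by $m$ elements. The problem is whether the converse holds. For differentiable manifolds and $m>d$, the converse is the theorem of Smale and Hirsch [Sm], [H]. For Stein manifolds and $m>d$, it is a theorem of Gromov and Eliashberg [GE]. We prove it for polynomial maps.

There are two parts. Part One (Sections 1–4) proves the converse for all $X$, singular or not, and classifies the immersions. Part Two (Sections 5–6) translates this, for smooth $X$, into criteria involving K-theory and Chern classes.

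Throughout, an *affine algebra* is a finitely generated commutative $k$-algebra, not necessarily reduced, and $K$ is an algebraic closure of $k$. We write $\mu(M)$ for the least number of generators of a module $M$, and $E_m(A)$ for the group generated by the elementary matrices.

### Discussion on Part One (Sections 1–4)

For smooth $X$, general projection gives an immersion in $\mathbb A^{2d}$ and a closed embedding in $\mathbb A^{2d+1}$. For embeddings of singular varieties, see Kaliman [Ka] and Srinivas [Sr]. Bloch, Murthy and Szpiro [BMS] showed that the top Segre class can prevent any improvement. Much has since been learned about $\mu(\Omega_A)$, notably from the splitting theorems of Murthy [Mu] and of Asok, Bachmann and Hopkins [ABH]. These theorems produce differential forms that generate $\Omega_A$, but they do not produce functions.

The main result (3.2) supplies the functions. *If $m>d$ and $\omega_1,\dots,\omega_m$ generate $\Omega_A$, then an element of $E_m(A)$ carries $(\omega_1,\dots,\omega_m)$ to a tuple $(df_1,\dots,df_m)$.* Hence (3.3), *the least $m$ for which $X$ immerses in $\mathbb A^m$ equals $\mu(\Omega_A)$ whenever $\mu(\Omega_A)>d$.*

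We also prove (3.4) that, *for $m>d$, two immersions are connected by polynomial homotopies of immersions if and only if their differentials are connected by polynomial homotopies of generating tuples.* Both results come from a theorem for families (3.1). Example (3.5) shows that $m>d$ is needed in every positive dimension.

Holomorphic flexibility theorems often fail for polynomial maps. See [LT] for the Oka properties and [Fe] for the uniqueness of embeddings in $\mathbb A^{2d+1}$. I know of no earlier proof of (3.2), even for smooth $X$.

The closest earlier work is [GE], see also [Gr, 2.1.5], and the plan of our proof is theirs. The forms are made exact one at a time, by solving a first order equation on the locus where the other forms fail to generate. Solving an underdetermined equation by algebraic operations is also a principle of Gromov [Gr, 2.3.8].

In the analytic setting, general position is reached by small perturbations. This is not available here, because an arbitrarily small polynomial perturbation of a generating tuple need not generate. We use two substitutes:

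1. The forms that are not yet exact are moved by elementary transformations (2.1), as in basic element theory [EE].
2. Each new function is moved by solutions of the homogeneous equation. There are enough of these, because they form a ring over which $A$ is integral (1.1).

Section 1 solves the equation and Section 2 contains the general position lemmas. The main results are stated in Section 3, and (3.1) is proved in Section 4.

### Discussion on Part Two (Sections 5–6)

Let $X$ be smooth and connected. We obtain the exact analogue (5.1) of Hirsch's theorem: *a projective module $Q$ of rank $c\ge1$ is the conormal module of an immersion in $\mathbb A^{d+c}$ if and only if $[\Omega_A]+[Q]=d+c$ in $K_0(A)$.* In particular (5.2), *a smooth affine complete intersection of any codimension immerses in $\mathbb A^{d+1}$.*

Now let $k$ be algebraically closed. If $\Omega_A$ is free and $d\ge2$, the immersions in $\mathbb A^{d+1}$ are classified by $SK_1(A)$ (5.3). The Segre classes are the only obstructions to immersion in $\mathbb A^{2d-1}$ for $d\ge2$, and in $\mathbb A^{2d-2}$ for $d\ge3$ (6.1).

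## Part One: Sections 1–4. Exact Differentials

## 1. Integration Modulo a System of Forms

In this section and the next, $C\to A$ is a homomorphism of affine algebras, $X=\operatorname{Spec}A$, and $\theta_0,\theta_1,\dots,\theta_s$ generate $\Omega_{A/C}$.

A *vertical arc* is a $k$-algebra homomorphism $\gamma:A\to K[[t]]$ that maps the image of $C$ into $K$. We also regard it as a morphism $\operatorname{Spec}K[[t]]\to X_K$. It induces a map
$$\gamma^*:\Omega_{A/C}\to K[[t]],\qquad \gamma^*(a\,df)=\gamma(a)\,\gamma(f)'.$$
A *leaf* of $(\theta_0;\theta_1,\dots,\theta_s)$ is a vertical arc such that
$$\gamma^*\theta_0=1,\qquad \gamma^*\theta_1=\dots=\gamma^*\theta_s=0.$$
A locally closed subset $S\subseteq X_K$ *contains* $\gamma$ if $\gamma$ factors through $S$ with its reduced structure.

**Theorem 1.1.** *Suppose that $X_K$ has a finite partition into locally closed subsets, none of which contains a leaf. Let*
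$$\delta:A\longrightarrow M=\Omega_{A/C}/(A\theta_1+\dots+A\theta_s)$$
*send $f$ to the class of $df$. Then*

1. *$\delta$ is surjective;*
2. *$A$ is integral over the subalgebra $\ker\delta$.*

We prove this in three lemmas, using the following notation. Choose a surjection of $C$-algebras $P=C[X_1,\dots,X_l]\to A$, written $p\mapsto\bar p$. The $P$-module $M$ is generated by $\theta_0$. So $M\cong P/J$, with $\theta_0$ corresponding to $1$, for an ideal $J$ that contains the kernel of $P\to A$.

By lifting the elements $\delta(\bar X_i)$ to $P$, we get a $C$-derivation $D:P\to P$ with
$$\delta(\bar p)=D(p)\,\theta_0\qquad\text{for all }p\in P.$$
Define ideals of $P$ by
$$J_0=J,\qquad J_{\nu+1}=J_\nu+P\cdot D(J_\nu).$$
Since $P$ is noetherian, $J_n=J_{n+1}$ for some $n$. Then $D(J_n)\subseteq J_n$.

The first lemma uses the familiar exponential of a derivation, as in [Se].

**Lemma 1.2.** *Under the hypothesis of (1.1), $J_n=P$.*

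*Proof.* Suppose not. Then $Z=\operatorname{Spec}P/J_n$ is a nonempty closed subscheme of $X$. Some member $S$ of the partition contains the generic point of an irreducible component of $Z_K$. So $S$ contains a nonempty open subset $U$ of $Z_K$.

Choose a $K$-point of $U$, regard it as a homomorphism $x:P\to K$, and put
$$\gamma(p)=\sum_{\nu\ge0}x(D^\nu p)\,\frac{t^\nu}{\nu!}.$$
By the Leibniz rule, $\gamma$ is a ring homomorphism. It maps $C$ into $K$. It kills $J_n$, because $J_n$ is stable under $D$ and is killed by $x$.

Thus $\gamma$ is a vertical arc in $Z_K$ whose closed point lies in $U$. Since $K[[t]]$ is local and reduced, $S$ contains $\gamma$.

We have $\gamma(p)'=\gamma(Dp)$. Therefore $\gamma^*$ agrees on exact forms, and hence on all forms, with the composite
$$\Omega_{A/C}\to M\cong P/J\xrightarrow{\ \gamma\ }K[[t]].$$
So $\gamma^*\theta_0=1$ and $\gamma^*\theta_j=0$ for $j\ge1$. Thus $S$ contains a leaf, a contradiction. ∎

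**Lemma 1.3.** *For every $\nu$, we have $J_{\nu+1}=J_\nu+D(J_\nu)$ as additive groups.*

*Proof.* For $c\in P$ and $q\in J_\nu$, we have $c\,Dq=D(cq)-q\,Dc$. ∎

**Lemma 1.4.** *Let $R_\nu=\{p\in P: Dp\in J_\nu\}$. Then $R_\nu$ is a $C$-subalgebra of $P$, and $R_{\nu+1}$ is integral over $R_\nu$.*

*Proof.* The first assertion follows from the Leibniz rule.

Let $p\in R_{\nu+1}$. By (1.3), there is $q\in J_\nu$ with $Dp-Dq\in J_\nu$. So $p-q\in R_\nu$. Also $D(q^2)=2q\,Dq\in J_\nu$, so $q^2\in R_\nu$. Hence $p=(p-q)+q$ is integral over $R_\nu$. ∎

*Proof of (1.1).* By (1.2) and repeated use of (1.3),
$$P=J_n\subseteq J+D(P).$$
This proves (1).

Next, $R_n=P$ by (1.2). So $P$ is integral over $R_0$ by (1.4). The image of $R_0$ in $A$ is $\ker\delta$, which proves (2). ∎

## 2. General Position

We keep the notation of Section 1 and fix $b\in C$. All the changes made in this section are multiples of $b$. Only $b=1$ is needed for the existence of immersions. The general case is used to keep the ends of a homotopy fixed.

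**Proposition 2.1.** *Suppose that all fibres of $X\to\operatorname{Spec}C$ have dimension at most $s$. Then there are $a_1,\dots,a_s\in A$ and a finite partition of $X_K\setminus V(b)$ into locally closed subsets, none of which contains a leaf of*
$$(\theta_0;\ \theta_1+ba_1\theta_0,\ \dots,\ \theta_s+ba_s\theta_0).$$

*Proof.* By generic smoothness and noetherian induction, we can partition $X_K\setminus V(b)$ into finitely many irreducible locally closed subvarieties $S$ with the following property. The map $S\to\operatorname{Spec}C_K$ factors through a smooth morphism $S\to T$, where $T$ is a locally closed subvariety of $\operatorname{Spec}C_K$. The relative dimension $e$ of $S\to T$ is at most $s$.

Fix $N>\dim A$. Choose generators of $A$ as a $k$-algebra, and let $V\subseteq A$ be the $k$-span of their monomials of degree at most $N$. We shall take $a=(a_1,\dots,a_s)$ in $V^s$.

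Fix one of the sets $S$. A *vertical $N$-jet* in $S$ is a morphism $\gamma:\operatorname{Spec}K[t]/(t^{N+1})\to S$ that factors through a fibre of $S\to T$. Since $S\to T$ is smooth, these jets form a variety of dimension $\dim S+Ne$. For such a jet, $\gamma^*\theta$ is defined in $K[t]/(t^N)$ for every $\theta\in\Omega_{A/C}$.

Let $\mathcal J$ be the open set of jets for which $\gamma^*\theta_0$ is a unit. Let $\mathcal I\subseteq\mathcal J\times V_K^s$ be the closed set of pairs $(\gamma,a)$ with
$$\gamma^*\theta_j+\gamma(b)\,\gamma(a_j)\,\gamma^*\theta_0=0\ \text{ in }K[t]/(t^N),\qquad j=1,\dots,s.\tag{$*$}$$
If $S$ contains a leaf of the system defined by $a$, then truncating the leaf gives a point of $\mathcal I$ over $a$. We show that the image of $\mathcal I$ in $V_K^s$ is not dense. We may assume that $\mathcal I$ is nonempty.

Let $\gamma\in\mathcal J$. Since $\gamma^*\theta_0$ is a unit, one of the chosen generators $x$ of $A$ satisfies $\gamma(x)=c_0+c_1t+\cdots$ with $c_1\ne0$. Hence $\gamma$ maps $V_K$ onto $K[t]/(t^{N+1})$. Also $\gamma(b)\in K^*$. So $(*)$ imposes exactly $sN$ independent affine linear conditions on $a$, and
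$$\dim\mathcal I\le\dim S+Ne+s\dim V-sN\le\dim A+s\dim V.$$

The group of $K$-automorphisms of $K[t]/(t^{N+1})$ has dimension $N$. It acts on $\mathcal J$ by reparametrization. The action is free, because each $\gamma\in\mathcal J$ is surjective on $A_K$.

The substitution $t\mapsto\rho(t)$ replaces $\gamma^*\theta$ by $(\gamma^*\theta)(\rho(t))\,\rho'(t)$. So it preserves $(*)$. Every nonempty fibre of $\mathcal I\to V_K^s$ therefore has dimension at least $N$, and the image has dimension at most
$$\dim A+s\dim V-N<s\dim V.$$

There are finitely many sets $S$, and $V^s$ is dense in $V_K^s$ because $k$ is infinite. So some $a\in V^s$ lies outside all these images. ∎

**Proposition 2.2.** *Suppose that all fibres of $X\to\operatorname{Spec}C$ have dimension at most $e$, where $e\ge1$. Let $R\subseteq A$ be a $k$-subalgebra over which $A$ is integral, and let $f\in A$. Then there is $r\in R$ such that all fibres of*
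$$X\setminus V(b)\longrightarrow\operatorname{Spec}C[T],\qquad T\mapsto f+br,$$
*have dimension at most $e-1$.*

*Proof.* Since $A$ is finitely generated, it is finite over $k[u_1,\dots,u_l]$ for some $u_1,\dots,u_l\in R$. Fix $N>\dim C$. Let $V\subseteq R$ be the $k$-span of the powers $u_i^\nu$ with $1\le\nu\le N$.

Let $y$ be a $K$-point of $\operatorname{Spec}C_b$, and let $X_y$ be the fibre over $y$. Call a pair $(y,r)$, with $r\in V_K$, *bad* if $f+br$ has a level set of dimension $e$ on $X_y$. Equivalently, $f+br$ is constant on some reduced irreducible component $Y$ of $X_y$ of dimension $e$.

The bad pairs form a constructible set. Indeed, they are the image of the closed locus where the morphism
$$(X\setminus V(b))_K\times V_K\longrightarrow(\operatorname{Spec}C[T])_K\times V_K$$
defined by $f+br$ has local fibre dimension at least $e$.

Fix $y$ and $Y$. Since $\dim Y\ge1$ and $A$ is finite over $k[u_1,\dots,u_l]$, some $u_i$ is nonconstant on $Y$. Its powers are linearly independent on $Y$. So the image of $V_K$ in $\mathcal O(Y)/K$ has dimension at least $N$. As $b(y)\ne0$, the set of $r$ for which $f+br$ is constant on $Y$ is empty or is an affine subspace of codimension at least $N$.

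Each $X_y$ has finitely many components. So the set of bad pairs has dimension at most
$$\dim C+\dim V-N<\dim V.$$
Any $r\in V$ outside the closure of its projection to $V_K$ has the required property. ∎

## 3. The Main Results in Part One

The results of this section are deduced from the next theorem, which is proved in Section 4.

**Theorem 3.1.** *Let $B\to A$ be a homomorphism of affine algebras such that all fibres of $\operatorname{Spec}A\to\operatorname{Spec}B$ have dimension at most $d$. Let $m>d$, and let $\omega_1,\dots,\omega_m$ generate $\Omega_{A/B}$. Suppose that $b\in B$ and $g_1,\dots,g_m\in A$ satisfy the following conditions.*

(a) *$\omega_j\equiv dg_j$ modulo $b\,\Omega_{A/B}$ for all $j$.*

(b) *Any $d$ of the functions $g_j$ define a quasi-finite morphism $\operatorname{Spec}A/bA\to\mathbb A^d_B$.*

*Then there are $f_1,\dots,f_m\in A$ and $\varepsilon\in E_m(A)$ such that $f_j\equiv g_j$ modulo $bA$ for all $j$, and*
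$$(df_1,\dots,df_m)=(\omega_1,\dots,\omega_m)\,\varepsilon.$$

For $b=1$, conditions (a) and (b) are empty. Taking also $B=k$, we obtain the main result.

**Theorem 3.2.** *Let $A$ be an affine algebra of dimension $d$. Let $m>d$, and let $\omega_1,\dots,\omega_m$ generate $\Omega_A$. Then there are $f_1,\dots,f_m\in A$ and $\varepsilon\in E_m(A)$ with*
$$(df_1,\dots,df_m)=(\omega_1,\dots,\omega_m)\,\varepsilon.$$
*In particular, $(f_1,\dots,f_m)$ is an immersion of $\operatorname{Spec}A$ in $\mathbb A^m$.*

**Corollary 3.3.** *Let $\operatorname{imm}X$ be the least $m$ such that $X=\operatorname{Spec}A$ immerses in $\mathbb A^m$. Then*
$$\mu(\Omega_A)\le\operatorname{imm}X\le\max\{\mu(\Omega_A),\,d+1\}.$$

*Proof.* The first inequality is clear. For the second, apply (3.2) to a smallest generating set, adding zero forms if it has fewer than $d+1$ elements. ∎

We turn to the classification. A *homotopy of generating tuples* is an $m$-tuple that generates $\Omega_A[\tau]=\Omega_{A[\tau]/k[\tau]}$. It joins its values at $\tau=0$ and $\tau=1$. A *regular homotopy* is a tuple $F\in A[\tau]^m$ whose differential $dF$ over $k[\tau]$ is such a homotopy. The *classes* below are taken for the equivalence relations that these homotopies generate.

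**Theorem 3.4.** *Let $A$ be an affine algebra of dimension $d$, and let $m>d$. Then $F\mapsto dF$ is a bijection from the regular homotopy classes of immersions $X\to\mathbb A^m$ to the homotopy classes of generating $m$-tuples of $\Omega_A$.*

*Proof.* For every $\varepsilon\in E_m(A)$, there is $\varepsilon(\tau)\in E_m(A[\tau])$ with $\varepsilon(0)=1$ and $\varepsilon(1)=\varepsilon$. So the map is surjective by (3.2).

Call an immersion *general* if any $d$ of its coordinates define a quasi-finite map to $\mathbb A^d$. Every immersion $F$ is quasi-finite, and the closure of its image has dimension at most $d$. A general linear projection to $\mathbb A^d$ is finite on this closure. So $F\sigma$ is general for some $\sigma\in GL_m(k)$. After scaling one coordinate, we may take $\sigma\in SL_m(k)=E_m(k)$. Then $F\sigma$ is regularly homotopic to $F$.

To prove injectivity, it is therefore enough to consider general immersions $F,G$ and a chain
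$$dF=\omega^{(0)},\ \omega^{(1)},\ \dots,\ \omega^{(l)}=dG,$$
where a homotopy $H_i(\tau)$ joins $\omega^{(i-1)}$ to $\omega^{(i)}$.

By (3.2) and the preceding paragraph, there are general immersions $F_i$ and matrices $\varepsilon_i\in E_m(A)$ with $dF_i=\omega^{(i)}\varepsilon_i$. We take $F_0=F$, $F_l=G$ and $\varepsilon_0=\varepsilon_l=1$. The generating tuple
$$H_i(\tau)\,\varepsilon_{i-1}(1-\tau)\,\varepsilon_i(\tau)$$
equals $dF_{i-1}$ at $\tau=0$ and $dF_i$ at $\tau=1$.

Apply (3.1) to this tuple and to $k[\tau]\to A[\tau]$, with
$$b=\tau(1-\tau),\qquad (g_1,\dots,g_m)=(1-\tau)F_{i-1}+\tau F_i.$$
Condition (a) holds because the two sides agree at $\tau=0$ and $\tau=1$. Condition (b) holds because $F_{i-1}$ and $F_i$ are general. We obtain a regular homotopy from $F_{i-1}$ to $F_i$. Hence $F$ and $G$ lie in the same class. ∎

**Example 3.5.** Theorem (3.2) fails for $m=d$, for every $d\ge1$. Let $E$ be the affine curve $y^2=x^3-1$. Its units are constant, and $\eta=dx/y$ is a basis of its module of differentials. The form $\eta$ is not exact, because it is regular at the point at infinity, where the differential of any nonconstant function on $E$ has a pole.

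Let $X=E^d$. Then $\Omega_A$ is free on the pullbacks $\eta_1,\dots,\eta_d$, and the units of $A$ are constant. An immersion in $\mathbb A^d$ would give
$$df_1\wedge\dots\wedge df_d=c\,\eta_1\wedge\dots\wedge\eta_d,\qquad c\in k^*.$$
The left side is exact. By the Künneth formula for de Rham cohomology, the right side is not. So $\operatorname{imm}X=d+1$ by (3.3), although $\mu(\Omega_A)=d$.

**Remark 3.6.** The proof does not show that the immersions in (3.2) can be chosen proper, and I do not know whether they can. Characteristic zero is used in (1.2) and (2.1). No claim is made in positive characteristic.

## 4. Proof of Theorem 3.1

Write $X=\operatorname{Spec}A$. For $i=0,1,\dots,m$, we construct $f_1,\dots,f_i\in A$ and modify the remaining forms, keeping their names, so that the following conditions hold.

(1) The tuple $(df_1,\dots,df_i,\omega_{i+1},\dots,\omega_m)$ lies in the $E_m(A)$-orbit of the original tuple.

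(2) We have $f_j\equiv g_j$ modulo $bA$ for $j\le i$, and $\omega_j\equiv dg_j$ modulo $b\,\Omega_{A/B}$ for $j>i$.

(3) All fibres of $(f_1,\dots,f_i):X\to\mathbb A^i_B$ have dimension at most $\max\{d-i,0\}$.

For $i=0$, these are hypotheses of the theorem. For $i=m$, conditions (1) and (2) are its conclusion.

Assume that they hold for $i-1$, where $1\le i\le m$. Let $C=B[T_1,\dots,T_{i-1}]$ map to $A$ by $T_j\mapsto f_j$, and put
$$s=m-i,\qquad e=\max\{d-i+1,0\}.$$
By (1), the $s+1$ forms $\omega_i,\dots,\omega_m$ generate
$$\Omega_{A/C}=\Omega_{A/B}/(A\,df_1+\dots+A\,df_{i-1}).$$
By (3), the fibres of $X\to\operatorname{Spec}C$ have dimension at most $e$. Since $m>d$, we have $e\le s$.

**Step 1. Removing the leaves.** Apply (2.1) with $\theta_j=\omega_{i+j}$ for $0\le j\le s$. For $j\ge1$, replace $\omega_{i+j}$ by $\omega_{i+j}+ba_j\omega_i$. This preserves (1) and (2). Now $X_K\setminus V(b)$ has a finite partition into locally closed sets that contain no leaf of $(\omega_i;\omega_{i+1},\dots,\omega_m)$.

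We claim that $V(b)$ contains no leaf either. Suppose that $\gamma$ is a leaf with $\gamma(b)=0$. By (2),
$$\gamma(g_j)=\gamma(f_j)\in K\quad(j<i),\qquad\qquad \gamma(g_j)'=\gamma^*\omega_j=0\quad(j>i).$$
Thus the elements of $B$, and the $m-1\ge d$ functions $g_j$ with $j\ne i$, are constant along $\gamma$. By (b), the arc $\gamma$ factors through a finite $K$-scheme. Since $K[[t]]$ is a domain and $K$ is algebraically closed, $\gamma(A)\subseteq K$. This contradicts $\gamma^*\omega_i=1$.

So the hypothesis of (1.1) holds.

**Step 2. Making $\omega_i$ exact.** Put
$$M=\Omega_{A/B}\Big/\Big(\sum_{j<i}A\,df_j+\sum_{j>i}A\,\omega_j\Big),$$
and let $\delta:A\to M$ be the induced $C$-derivation. By (1.1), $\delta$ is surjective and $A$ is integral over $R=\ker\delta$.

By (2), we can write $\omega_i=dg_i+b\eta$. Choose $h\in A$ such that $\delta(h)$ is the class of $\eta$. For $r\in R$, put
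$$f_i=g_i+bh+br.$$
Since $\delta(b)=\delta(r)=0$, the forms $df_i$ and $\omega_i$ have the same class in $M$. That is,
$$df_i=\omega_i+\sum_{j<i}c_j\,df_j+\sum_{j>i}c_j\,\omega_j$$
for some $c_j\in A$. So replacing $\omega_i$ by $df_i$ is a product of elementary transformations. Also $f_i\equiv g_i$ modulo $bA$. Hence (1) and (2) hold for $i$, for every choice of $r$.

**Step 3. Lowering the fibre dimension.** If $i>d$, then $e=0$ and (3) holds with $r=0$.

Let $i\le d$. Apply (2.2) to $R$ and $f=g_i+bh$. It gives $r\in R$ such that the fibres of $(f_1,\dots,f_i)$ over points with $b\ne0$ have dimension at most $e-1=d-i$.

Over points with $b=0$, this map coincides with $(g_1,\dots,g_i)$. By (b), the functions $g_{i+1},\dots,g_d$ map each of these fibres quasi-finitely to affine $(d-i)$-space. So these fibres also have dimension at most $d-i$.

Thus (3) holds for $i$. The induction is finished, and (3.1) is proved. ∎

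## Part Two: Sections 5–6. Smooth Varieties and Chern Classes

In this part, $X=\operatorname{Spec}A$ is smooth and connected, of dimension $d$. The *conormal module* of an immersion $F:X\to\mathbb A^m$ is the kernel of the surjection $dF:A^m\to\Omega_A$. It is projective of rank $m-d$.

## 5. The Theorem of Hirsch

We use the theorem of Bass [Ba] that a stably free module of rank greater than $d$, over a noetherian ring of dimension $d$, is free.

**Theorem 5.1.** *Let $Q$ be a projective $A$-module of rank $c\ge1$. Then $Q$ is isomorphic to the conormal module of an immersion $X\to\mathbb A^{d+c}$ if and only if $[\Omega_A]+[Q]=d+c$ in $K_0(A)$.*

*Proof.* The condition is necessary, because the surjection $dF$ splits.

Conversely, suppose that it holds. Then $\Omega_A\oplus Q$ is stably free of rank $d+c>d$, so it is free. This gives a surjection $A^{d+c}\to\Omega_A$ with kernel isomorphic to $Q$. By (3.2), its composite with some automorphism of $A^{d+c}$ is the differential of an immersion. The kernel of this composite is again isomorphic to $Q$. ∎

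**Corollary 5.2.** *If $\Omega_A$ is stably free, then $X$ immerses in $\mathbb A^{d+1}$. This applies in particular when $X$ is a smooth complete intersection in some $\mathbb A^n$.*

*Proof.* Take $Q=A$ in (5.1). If $X$ is defined in $\mathbb A^n$ by an ideal $I$ generated by a regular sequence, then $I/I^2$ is free and $\Omega_A\oplus I/I^2\cong A^n$. ∎

The next result uses two known theorems.

- Vorst [V]: for a smooth affine algebra $A$ over a field and $n\ge3$, we have $GL_n(A[\tau])=E_n(A[\tau])\,GL_n(A)$.
- Rao and van der Kallen [RK]: if $A$ is smooth of dimension $d\ge2$ over an algebraically closed field, then $SL_{d+1}(A)/E_{d+1}(A)\cong SK_1(A)$.

**Theorem 5.3.** *Suppose that $d\ge2$ and that $\Omega_A$ is free, and fix a basis. Then the regular homotopy classes of immersions $X\to\mathbb A^{d+1}$ correspond bijectively to the cosets of $E_{d+1}(A)$ in $SL_{d+1}(A)$. If $k$ is algebraically closed, they correspond bijectively to the elements of $SK_1(A)$.*

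*Proof.* By (3.4), it is enough to classify generating $(d+1)$-tuples up to homotopy.

Over $A$ or $A[\tau]$, such a tuple is a $d\times(d+1)$ matrix whose maximal minors generate the unit ideal. So it can be completed by a last row to a matrix $\alpha$ of determinant $1$. If $\alpha'$ is another such completion, then $\alpha'\alpha^{-1}$ has determinant $1$ and agrees with the identity in its first $d$ rows. So $\alpha'\alpha^{-1}$ is elementary.

Thus each tuple over $A$ determines a coset $E_{d+1}(A)\alpha$, and every coset occurs. Tuples with the same coset are homotopic, because elementary matrices are homotopic to the identity.

Conversely, complete a homotopy to $\alpha(\tau)\in SL_{d+1}(A[\tau])$. By Vorst's theorem, $\alpha(1)\alpha(0)^{-1}\in E_{d+1}(A)$. So homotopic tuples have the same coset. The last assertion now follows from the theorem of Rao and van der Kallen. ∎

## 6. Results on Segre Classes

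Here $k$ is algebraically closed, still of characteristic zero. Define $s_i\in CH^i(X)$ by
$$c(\Omega_A)^{-1}=1+s_1+\dots+s_d.$$
We use the following results about a projective $A$-module $Q$.

- Forster [Fo]: $Q$ is generated by $d+\operatorname{rank}Q$ elements.
- Murthy [Mu]: if $Q$ has rank $d$ and $c_d(Q)=0$ in $CH^d(X)$, then $Q$ has a free direct summand of rank one.
- Asok, Bachmann and Hopkins [ABH]: if $Q$ has rank $d-1\ge1$ and $c_{d-1}(Q)=0$ in $CH^{d-1}(X)$, then $Q$ has a free direct summand of rank one.

**Theorem 6.1.**

1. *For $d\ge2$, the variety $X$ immerses in $\mathbb A^{2d-1}$ if and only if $s_d=0$.*
2. *For $d\ge3$, the variety $X$ immerses in $\mathbb A^{2d-2}$ if and only if $s_d=0$ and $s_{d-1}=0$.*

*Proof.* The conormal module of an immersion in $\mathbb A^m$ has rank $m-d$ and total Chern class $1+s_1+\dots+s_d$. So $s_i=0$ for $i>m-d$. This is the obstruction used in [BMS], and it gives necessity in both cases.

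For sufficiency, use Forster's bound to write $\Omega_A\oplus Q\cong A^{2d}$. Then $Q$ has rank $d$ and $c_i(Q)=s_i$.

If $s_d=0$, Murthy's theorem gives $Q\cong Q_1\oplus A$. The module $Q_1$ has rank $d-1\ge1$, and $[\Omega_A]+[Q_1]=2d-1$. So (5.1) proves (1).

If also $s_{d-1}=0$, then $c_{d-1}(Q_1)=0$, and $Q_1\cong Q_2\oplus A$ by [ABH]. For $d\ge3$, the module $Q_2$ has rank $d-2\ge1$, and $[\Omega_A]+[Q_2]=2d-2$. So (5.1) proves (2). ∎

**Corollary 6.2.** *Let $X$ be a smooth affine threefold over an algebraically closed field of characteristic zero. Then*

1. *$\operatorname{imm}X=6$ if $s_3\ne0$;*
2. *$\operatorname{imm}X=5$ if $s_3=0$ and $s_2\ne0$;*
3. *$\operatorname{imm}X=4$ if $s_3=0$, $s_2=0$ and $\Omega_A$ is not free.*

*If $\Omega_A$ is free, then $\operatorname{imm}X$ is $3$ or $4$, and both values occur.*

*Proof.* By Forster's bound and (3.3), $\operatorname{imm}X\le6$. An immersion in $\mathbb A^3$ forces $\Omega_A$ to be free. The three cases now follow from (6.1). The last statement follows from (3.3), with the examples $\mathbb A^3$ and (3.5). ∎

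## References

[ABH] A. Asok, T. Bachmann and M. J. Hopkins, *On $\mathbb P^1$-stabilization in unstable motivic homotopy theory*, arXiv:2306.04631.

[Ba] H. Bass, *Algebraic K-Theory*, Benjamin (1968).

[BMS] S. Bloch, M. P. Murthy and L. Szpiro, *Zero cycles and the number of generators of ideals*, Mém. Soc. Math. France **38** (1989), 51–74.

[EE] D. Eisenbud and E. G. Evans, *Generating modules efficiently: theorems from algebraic K-theory*, J. Algebra **27** (1973), 278–305.

[Fe] T. Fedorov, *Zero-cycles and inequivalent embeddings of smooth affine varieties into affine space*, arXiv:2612.48752.

[Fo] O. Forster, *Über die Anzahl der Erzeugenden eines Ideals in einem Noetherschen Ring*, Math. Z. **84** (1964), 80–87.

[GE] M. Gromov and Ya. Eliashberg, *Nonsingular mappings of Stein manifolds*, Funct. Anal. Appl. **5** (1971), 156–157.

[Gr] M. Gromov, *Partial Differential Relations*, Springer-Verlag (1986).

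[H] M. W. Hirsch, *Immersions of manifolds*, Trans. Amer. Math. Soc. **93** (1959), 242–276.

[Ka] S. Kaliman, *Extensions of isomorphisms between affine algebraic subvarieties of $k^n$ to automorphisms of $k^n$*, Proc. Amer. Math. Soc. **113** (1991), 325–334.

[LT] F. Lárusson and T. T. Truong, *Approximation and interpolation of regular maps from affine varieties to algebraic manifolds*, Math. Scand. **125** (2019), 199–209.

[Mu] M. P. Murthy, *Zero cycles and projective modules*, Ann. of Math. **140** (1994), 405–434.

[RK] R. A. Rao and W. van der Kallen, *Improved stability for $SK_1$ and $WMS_d$ of a non-singular affine algebra*, Astérisque **226** (1994), 411–420.

[Se] A. Seidenberg, *Differential ideals in rings of finitely generated type*, Amer. J. Math. **89** (1967), 22–42.

[Sm] S. Smale, *The classification of immersions of spheres in Euclidean spaces*, Ann. of Math. **69** (1959), 327–344.

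[Sr] V. Srinivas, *On the embedding dimension of an affine variety*, Math. Ann. **289** (1991), 125–132.

[V] T. Vorst, *The general linear group of polynomial rings over regular rings*, Comm. Algebra **9** (1981), 499–509.
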